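\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{C})}

\begin{document}

\title[Undecidability of double sliceness for links]{Undecidability of double sliceness and of the smooth slice Euler characteristic for links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether an oriented link is a cross-section of an unknotted 2-sphere, in either the smooth or the topological category. The obstruction combines signature invariants of Casson-Gordon type with an extension theorem for unitary representations. As a second application, we prove that the smooth slice Euler characteristic of links is not computable, and that it can increase when the 4-ball is replaced by an integral homology ball.
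\end{abstract}
\maketitle

\section{Introduction}
If an oriented surface in $S^4$ meets the equator $S^3$ transversally, the intersection is an oriented link, called its \textit{cross-section}. In 1962 Fox asked which knots are cross-sections of an unknotted 2-sphere \cite{Fox62}. A long list of obstructions has grown out of this question (e.g.\ \cite{Sum71, Mei15, LM15}). Livingston and Meier made it quantitative by introducing the double slice genus \cite{LM15}. Chen used Casson-Gordon invariants to show that this genus is unbounded on ribbon knots \cite{Che21}, and further lower bounds were found by Orson-Powell \cite{OP21} and Kim-Kim \cite{KK26}. The question for links was taken up by McCoy-McDonald \cite{MM24} and Conway-Orson \cite{CO22}. We work with the following definition.

\begin{defn}
The double slice genus $g_{ds}(L)$ of an oriented link $L\subset S^3$ is the least genus of a connected smooth surface in $S^4$ which bounds a handlebody and has cross-section $L$. The link is \textit{smoothly doubly slice} if $g_{ds}(L)=0$. Using locally flat embeddings gives the notion of a \textit{topologically doubly slice} link.
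\end{defn}

Such links are also called weakly doubly slice. One would like to complete the list of obstructions, so that it decides every case. Our first result shows that for links this is impossible.

\begin{thm}\label{thm ds}
There is an algorithm which converts a polynomial $P$ in several variables with integer coefficients into an oriented link $L$ with the following properties.
\begin{enumerate}[(i)]
\item If $P$ has an integer zero, then $L$ is smoothly doubly slice.
\item If $P$ has no integer zero, then every locally flat 2-sphere with cross-section $L$ has a non-abelian knot group.
\end{enumerate}
Consequently, no algorithm decides whether a link is smoothly doubly slice, or whether it is topologically doubly slice. This remains true for links with a certain fixed number of components.
\end{thm}

The polynomials without integer zeros cannot be listed by an algorithm \cite{Mat93}. So every computable list of obstructions misses some link that is not doubly slice.

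The same question can be asked about surfaces in one 4-ball. Here we use the following extension of the slice genus to links.

\begin{defn}
The slice Euler characteristic $\chi_4(L)$ is the largest Euler characteristic of a smooth oriented surface in $D^4$ which has boundary $L$ and no closed components. Using locally flat surfaces defines $\chi_4^{top}(L)$.
\end{defn}

For a knot, $\chi_4=1-2g_4$. De Mesmay, Rieck, Sedgwick and Tancer proved that computing $\chi_4$ is NP-hard \cite{dMRST21}. We show that it cannot be computed at all.

\begin{thm}\label{thm chi}
There is an algorithm which converts a polynomial $P$ with integer coefficients into an oriented link $L$ and an integer $\chi_0$ with the following properties.
\begin{enumerate}[(i)]
\item If $P$ has an integer zero, then $\chi_4(L)\geq\chi_0$.
\item If $P$ has no integer zero, then $\chi^{top}_4(L)<\chi_0$.
\end{enumerate}
In particular, the smooth slice Euler characteristic is not computable.
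\end{thm}

The lower bound in (ii) uses the fact that $D^4$ is simply connected, and the proof gives the following.

\begin{cor}\label{cor ball}
There is a link $L\subset S^3$ which bounds, in a smooth integral homology 4-ball, a smooth oriented surface without closed components whose Euler characteristic exceeds $\chi_4^{top}(L)$.
\end{cor}

We outline the proof of Theorem \ref{thm ds}. The link $L$ is a common cross-section of a family of ribbon 2-knots $\Sigma(a)$, $a\in\Z^n$. An integer zero of $P$ gives an unknotted member of the family. If there is no zero, then the group of every member has a non-abelian finite quotient. Signature invariants force the two halves of an arbitrary sphere with cross-section $L$ to agree with those of some $\Sigma(a)$ in all nilpotent quotients. This does not by itself detect knotting, since the nilpotent quotients of a 2-knot group are cyclic. However, a parity argument shows that it is enough to transfer unitary representations from $\Sigma(a)$ to the given sphere.

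\begin{rmk}
Several ideas come from earlier work. Satellite operations with large signature are a standard device in concordance, see \cite{COT04, Har08}. Degree arguments for extending unitary representations go back to Gerstenhaber and Rothaus \cite{GR62}, and Levine brought varieties of unitary representations into link concordance \cite{Lev94}. McDonald distinguished $S^4$ from homology 4-spheres by means of representations supplied by gauge theory \cite{McD22}. Our presentations collapse when certain words are trivial, as in the Adian-Rabin theorem and its balanced variants due to Bridson \cite{Bri15} and Lishak \cite{Lis17}.
\end{rmk}

The paper is arranged in the following way. Subsections 2.1--2.2 develop the obstruction, and Subsection 2.3 encodes Diophantine equations in a group. The links are built in Subsection 2.4 and Theorem \ref{thm ds} is proved in Subsection 2.5. Section 3 proves Theorem \ref{thm chi} and Corollary \ref{cor ball}. Two computations in free Lie algebras are deferred to the appendix.

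\section{Undecidability of double sliceness}
All surfaces in $D^4$ are oriented, properly embedded and without closed components. A surface is \textit{planar} if each component has genus zero. Locally flat surfaces have normal bundles (\cite{FQ90}, Section 9.3), so they have exteriors. We write $[g,h]=ghg^{-1}h^{-1}$, and $\gamma_kG$ for the lower central series, with $\gamma_1G=G$ and $\gamma_\omega G=\bigcap_k\gamma_kG$.

\subsection{Planar surfaces and unitary representations}
For a locally flat surface $F\subset D^4$ let $\pi=\pi_1(D^4-F)$ and
$$\Pi(F)=\pi/\gamma_\omega\pi.$$
The group $H_1(\Pi(F))$ is free abelian on the meridians of the components of $F$. By a \textit{basis} of $\Pi(F)$ we mean a tuple of elements which maps to a basis of $H_1$. Throughout this subsection we assume
\begin{equation}\label{standing}
F\text{ is planar, and the longitudes of }\partial F\text{ lie in }\gamma_\omega\pi_1(S^3-\partial F).
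\end{equation}

\begin{prop}\label{free}
Let $\Pi=\Pi(F)$, and let $\Phi$ be the free group on a basis of $\Pi$.
\begin{enumerate}[(i)]
\item The map $\Phi/\gamma_k\Phi\to\Pi/\gamma_k\Pi$ is an isomorphism for every $k$. Hence $\Pi$ is residually a finite 2-group, and $\bigoplus_k\gamma_k\Pi/\gamma_{k+1}\Pi$ is a free Lie ring.
\item Commuting non-trivial elements of $\Pi$ have proportional leading terms in this Lie ring. The centralizer of a basis element consists of its powers.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Dwyer's theorem \cite{Dwy75}, a homomorphism from a free group to $\pi$ which is an isomorphism on $H_1$ is an isomorphism on all lower central quotients, provided that all the maps $H_2(\pi)\to H_2(\pi/\gamma_k\pi)$ vanish. Now $H_2(\pi)$ is a quotient of $H_2(D^4-F)\cong H_1(F)$, which is generated by the tori lying over curves in $F$. As $F$ is planar, the peripheral tori of $\partial F$ suffice. Their longitudes die in $\pi/\gamma_k\pi$, so their fundamental classes die as well. The remaining assertions are standard properties of free nilpotent groups.

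(ii) Commuting elements of a free Lie algebra over $\Q$ are proportional \cite{Reu93}. If $g$ commutes with a basis element $x$, it follows that $gx^{-a}\in\gamma_2\Pi$ for some $a\in\Z$. This element still commutes with $x$, so it is trivial.
\end{proof}

The next result is the one that takes us beyond nilpotent quotients.

\begin{thm}\label{unitary}
Suppose in addition that the image of $\Phi$ contains a meridian of each component of $F$. Then every representation $\Phi\to U(d)$ extends to $\Pi$.
\end{thm}

\begin{proof}
Let $\mathbf U$ be the real algebraic group with real points $U(d)$, and let $b$ be the rank of $\Phi$. Since $\Pi$ is finitely generated, $\mathbf R=\mathrm{Hom}(\Pi,\mathbf U)$ is an affine scheme of finite type over $\R$, and its set of real points is compact. We must show that the restriction map $\mathrm{res}\colon\mathbf R\to\mathbf U^b$ is surjective on real points.

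If $A$ is a local Artin $\R$-algebra with residue field $\R$, then the kernel of $\mathbf U(A)\to\mathbf U(\R)$ is nilpotent. By Proposition \ref{free}, the groups $\Phi$ and $\Pi$ have the same homomorphisms to this kernel. So $\mathrm{res}$ induces an isomorphism of completed local rings at the trivial representation $1$, that is, it is \'etale at $1$. It follows that $1$ lies on a unique irreducible component $\mathbf C$ of $\mathbf R$, and that $\mathbf C\to\mathbf U^b$ is dominant and generically finite. Moreover, $\mathrm{res}$ is a local homeomorphism on real points near $1$.

Choose a non-empty Zariski open set $\mathbf O\subset\mathbf U^b$ over which $\mathbf C$ is a finite \'etale cover, say of degree $\delta$. Non-real points occur in conjugate pairs. So the number of real points of $\mathbf C$ over any point of $\mathbf O(\R)$ is congruent to $\delta$ modulo $2$. The set $\mathbf O(\R)$ is dense in $U(d)^b$, because $U(d)^b$ is a connected real analytic manifold which is Zariski dense in $\mathbf U^b$.

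As $D^4$ is simply connected, the meridians normally generate $\Pi$. Hence $1$ is the only real point of $\mathbf R$ over $1$. By compactness, every point of $U(d)^b$ close to $1$ has exactly one real preimage, and it lies on $\mathbf C$. Therefore $\delta$ is odd. The image of $\mathbf R(\R)$ thus contains $\mathbf O(\R)$, and being compact it is all of $U(d)^b$.
\end{proof}

Integer variables will enter through an equation whose solutions in $\Pi$ are indexed by $\Z$.

\begin{defn}
A word in letters $e,f_1,\dots,f_r,h_1,\dots,h_r$, $r\geq1$, is \textit{rigid} if it has the form
$$W=\prod_{i=1}^r\big[[e,f_i],[e,h_i]\big]^i\cdot B,$$
where $B$ lies in $\gamma_5$ of the free group on these letters.
\end{defn}

\begin{prop}\label{rigid}
Let $W$ be a rigid word and fix a basis of $\Pi(F)$. Let $p=(p_i)$ be a tuple of distinct elements of the basis, and let $q=(q_i)$ be a tuple of conjugates of elements of the basis. If $W(q)=W(p)$, then there is an integer $a$ with $q_i=W(p)^ap_iW(p)^{-a}$ for all $i$.
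\end{prop}

This is proved in Appendix A.

\subsection{Planar surfaces and signature invariants}
Let $U$ be an unlink with $\ell$ components, and let $\Phi_U=\pi_1(S^3-U)$. Let $\eta\subset S^3-U$ be a link which is trivial in $S^3$. Let $J$ be the connected sum of $\ell+1$ right-handed trefoils. Replace a neighborhood of each component of $\eta$ by the exterior of $J$, so that the meridian of $J$ is the longitude of that component and the longitude of $J$ is its meridian. The ambient manifold is again $S^3$, and $U$ becomes the satellite link $L=U(\eta,J)$.

Collapsing each knot exterior to a solid torus gives a homology equivalence from the exterior of $L$ to that of $U$. By Stallings' theorem \cite{Sta65}, the epimorphism $\pi_1(S^3-L)\to\Phi_U$ is an isomorphism on lower central quotients. It kills the longitudes. So every planar surface $F$ bounded by $L$ satisfies (\ref{standing}), and $\pi_1(S^3-L)\to\Pi(F)$ factors through $\Phi_U$.

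\begin{prop}\label{signature}
For every locally flat planar surface $F$ bounded by $L$, the map $\Phi_U\to\Pi(F)$ kills each component of $\eta$.
\end{prop}

\begin{proof}
Let $E$ be the exterior of $F$. By Proposition \ref{free}, it suffices to consider a homomorphism $\phi\colon\pi_1(E)\to Q$ to a finite 2-group. For a compact oriented 4-manifold $Z$ with a $Q$-cover $\widetilde Z$, put $\mathrm{def}(Z)=\sigma(\widetilde Z)/|Q|-\sigma(Z)$. This depends only on the cover of $\partial Z$, by Novikov additivity and because the signature of closed topological manifolds is multiplicative in finite covers \cite{Sch70}.

We have $\sigma(E)=0$ since $E\subset D^4$. All composition factors of the $Q$-module $\mathbb F_2[Q]$ are trivial, so $b_2(\widetilde E)\leq|Q|\dim H_2(E;\mathbb F_2)$ (cf.\ Proposition 1.4 of \cite{Gil81}). Hence
$$|\mathrm{def}(E)|\leq b_1(F)\leq\ell.$$

We compute the same number from another 4-manifold. The linking numbers of $L$ vanish, so the normal bundle of $F$ has a trivialization which restricts to the $0$-framing. Thus $\partial E$ is obtained by the satellite operation along $\eta$ from $M=E_U\cup(F\times S^1)$, where $E_U$ is the exterior of $U$. Now $E_U$ is a connected sum of solid tori, and these solid tori close up each component of $F\times S^1$ to a copy of $S^2\times S^1$. Hence $M$ is a connected sum of copies of $S^1\times S^2$, and it bounds a 1-handlebody $H$ with the same fundamental group. By Stallings' theorem again, the restriction of $\phi$ to $\partial E$ factors through $\pi_1(M)$.

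Let $Z_J$ be a 4-manifold bounded by the $0$-surgery on $J$, over which the abelianization map to $\Z$ extends. Its $d$-fold cyclic cover $Z_{J,d}$ satisfies
$$\sigma(Z_{J,d})-d\,\sigma(Z_J)=\sum_{\omega^d=1}\sigma_J(\omega),$$
up to a sign convention (\cite{CG78}, Lemma 3.1). For each component $\eta_i$, glue the surgery solid torus in a copy of $\partial Z_J$ to the neighborhood of $\eta_i$ in $\partial H$. The resulting manifold $Z$ has boundary $\partial E$, and $\phi$ extends over it.

Let $d_i$ be the order of $\phi(\eta_i)$. Then $\widetilde Z$ is a union of 1-handlebodies and, for each $i$, of $|Q|/d_i$ copies of $Z_{J,d_i}$. Each copy is attached along one solid torus, whose core is non-zero in $H_1(Z_{J,d_i};\Q)$. The Mayer-Vietoris sequence gives
$$|\mathrm{def}(Z)|=\Big|\sum_i\frac1{d_i}\sum_{\omega^{d_i}=1}\sigma_J(\omega)\Big|.$$
Here $\sigma_J\leq0$, and $\sigma_J(\omega)=-2(\ell+1)$ when $\mathrm{Re}\,\omega\leq0$. If some $d_i>1$, then at least half of the $d_i$-th roots of unity have $\mathrm{Re}\,\omega\leq0$. This gives $|\mathrm{def}(Z)|\geq\ell+1$, a contradiction.
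\end{proof}

The satellite operation can be carried out without changing a given 2-knot.

\begin{lem}\label{satellite}
Let $\Sigma\subset S^4$ be a smooth sphere with cross-section $U$. Suppose that in each hemisphere $\eta$ bounds disjoint smooth disks which miss $\Sigma$, and which are simultaneously boundary-parallel in $D^4$. Then $U(\eta,J)$ is the cross-section of a sphere equivalent to $\Sigma$.
\end{lem}

\begin{proof}
The disks form disjoint 2-spheres in $S^4-\Sigma$. A neighborhood of one of them, together with its intersection with $S^3$, can be identified with the exterior in $(S^4,S^3)$ of an unknot in $S^3$. Replace it by the exterior of $J$ in $(S^4,S^3)$. On the equator this is the satellite operation.

The circle $J$ is isotopic to the unknot in $S^4$. The isotopy respects the Seifert framings, since only one of the two framings of a circle in $S^4$ extends over a surface. Hence the pair $(S^4,\Sigma)$ is unchanged up to diffeomorphism.

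Each new hemisphere consists of the exterior of the boundary-parallel disks, a boundary sum of copies of $S^1\times D^2\times I$, with a 4-ball attached along each $S^1\times D^2\times\{0\}$. So it is a 4-ball, and by Cerf's theorem the new equator is standard.
\end{proof}

\subsection{Diophantine equations in a group}\label{sub dioph}
By adding unknowns, we convert the equation $P=0$ into a system $\cS$ in unknowns $a_1,\dots,a_k$, whose equations have the forms
$$a_i=C,\qquad a_i+a_j=a_l,\qquad a_ia_j=a_l,$$
with $C\in\Z$. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat93}, solvability over $\Z$ is undecidable, even for one system in which only a single constant $C$ varies.

We associate to $\cS$ some words in letters $y_0,y_1,\tau_1,\tau_2,\dots$, namely \textit{bases} $x_1,\dots,x_n$ and \textit{tests} $w_1,\dots,w_t$. Write $z=(y_0y_1)^6$ and put $x_1=\dots=x_k=y_0$.
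\begin{itemize}
\item An equation $a_i=C$ contributes the test $\tau_iy_0^{-C}$.
\item An equation $a_i+a_j=a_l$ contributes the test $\tau_i\tau_j\tau_l^{-1}$.
\item An equation $a_ia_j=a_l$ contributes three new bases
$$x_\kappa=z,\qquad x_{\kappa+1}=y_0z,\qquad x_{\kappa+2}=\tau_iz$$
and the two tests $\tau_{\kappa+1}(\tau_j\tau_\kappa)^{-1}$ and $\tau_{\kappa+2}(\tau_l\tau_\kappa)^{-1}$.
\end{itemize}

Let $N=12t+13$ and
$$\Gamma=\big\langle s,y_0,\dots,y_N\ \big|\ y_0=[s,y_0],\ \ y_{i+1}=(y_iy_{i+1})y_i(y_iy_{i+1})^{-1}\ \ (0\leq i<N)\big\rangle.$$
The first relation says $sy_0s^{-1}=y_0^2$. The others are braid relations, so $z$ commutes with $y_0$. For $a\in\Z^n$, set $\tau_j=x_j^{a_j}$ in increasing order of $j$. This defines elements $x_j(a)$, $\tau_j(a)$ and $w_i(a)$ of the abelian subgroup $\langle y_0,z\rangle$.

Divide $y_4,y_7,y_{10},\dots,y_N$ into $t+1$ groups of four, and let $g_0,\dots,g_t$ be the products of these groups. Finally, put
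$$\Omega(v_1,\dots,v_t)=g_0\,[g_1,v_1]\cdots[g_t,v_t]\,g_0^{-1},\qquad
S=\begin{pmatrix}\sqrt2&0\\0&1/\sqrt2\end{pmatrix},\qquad T=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$

\begin{prop}\label{machine}
\leavevmode
\begin{enumerate}[(i)]
\item If $\cS$ is solvable, then there is $a\in\Z^n$ with $w_i(a)=1$ for all $i$.
\item Suppose $\cS$ is not solvable, and let $a\in\Z^n$. Send $s$ to $S$ and $y_0$ to $T$. There is a value of $y_1$ in $\SL$ for which some $w_i(a)$ becomes a non-trivial power of $T$. This assignment extends to a representation $\Gamma\to\SL$ with any prescribed values of $g_0,\dots,g_t$.
\item Let $v_1,\dots,v_t\in\SL$ be matrices which are not all central. Then every non-central diagonal matrix equals $\Omega(v_1,\dots,v_t)$ for some values of $g_0,\dots,g_t$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Collecting terms, each $w_i(a)$ has the form $y_0^\alpha z^\beta$. For the four kinds of tests, $(\alpha,\beta)$ is respectively
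\begin{gather*}
(a_i-C,\ 0),\qquad(a_i+a_j-a_l,\ 0),\\
(a_{\kappa+1}-a_j,\ a_{\kappa+1}-a_\kappa),\qquad(a_ia_{\kappa+2}-a_l,\ a_{\kappa+2}-a_\kappa).
\end{gather*}
These all vanish exactly when $(a_1,\dots,a_k)$ solves $\cS$ and $a_\kappa=a_{\kappa+1}=a_{\kappa+2}=a_j$ for each product equation.

(ii) For $0\neq v\in\C^2$ let $T_v(\xi)=\xi+\det(v,\xi)v$, so that $T=T_{(1,0)}$. The matrices $T$ and $T_{(0,1)}$ satisfy the braid relation, and their product has order $6$. By conjugation, $T_v$ and $T_{v'}$ satisfy the braid relation whenever $\det(v,v')=1$.

Some test has $(\alpha,\beta)\neq(0,0)$. If $\alpha\neq0$, send $y_1$ to $T_{(0,1)}$, and the test becomes $T^\alpha$. Otherwise send $y_1$ to $T$, and the test becomes $T^{12\beta}$.

Any two non-zero vectors $v,v'''$ are the ends of a chain $v,v',v'',v'''$ with consecutive determinants $1$. Indeed, choose $v'$ with $\det(v,v')=1$ and not parallel to $v'''$, and solve two linear equations for $v''$. Hence $y_4,y_7,\dots,y_N$ can be sent to arbitrary matrices $T_v$. The product $T\,T_{(0,\lambda)}$ has trace $2-\lambda^2$, so every matrix with trace different from $\pm2$ is a product of two $T_v$'s. Every element of $\SL$ is a product of two such matrices. Thus the $g_i$ can be prescribed.

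(iii) A non-central $v_i$ is conjugate to a matrix $\left(\begin{smallmatrix}\zeta&1\\0&1/\zeta\end{smallmatrix}\right)$, whose commutator with $\left(\begin{smallmatrix}1&0\\\lambda&1\end{smallmatrix}\right)$ has trace $2+\lambda^2$. So we can choose $g_i$ such that $[g_i,v_i]$ is conjugate to the given matrix. Let $g_0$ be the conjugating matrix, and let the other $g_j$ be the identity.
\end{proof}

\subsection{Construction of the links}
We first write down Wirtinger presentations depending on $a\in\Z^n$, in three steps.

\textbf{Step 1.} Take generators $m,m'$ and $\alpha_{i1},\dots,\alpha_{i4}$ for $0\leq i\leq N$. Use the abbreviations
$$m^*=m'm(m')^{-1},\qquad s=m(m^*)^{-1}=[m,m'],\qquad y_i=\alpha_{i1}\alpha_{i2}^{-1}\alpha_{i3}\alpha_{i4}^{-1},$$
and impose the relations
\begin{equation}\label{layers}
\begin{gathered}
\alpha_{01}=m,\quad\alpha_{02}=m^*,\quad\alpha_{03}=y_0m^*y_0^{-1},\quad\alpha_{04}=y_0my_0^{-1},\\
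\alpha_{i+1,l}=(y_iy_{i+1})\,\alpha_{il}\,(y_iy_{i+1})^{-1}.
\end{gathered}
\end{equation}
Call the resulting group $\Gamma'$. Adjoining the $y_i$ as generators and eliminating the $\alpha_{il}$, we see that $\Gamma'$ is generated by $m,m',y_0,\dots,y_N$ subject only to the relations of $\Gamma$, with $s=[m,m']$.

\textbf{Step 2.} For $j=1,\dots,n$ in turn, we choose a rigid word $W_j$ and a tuple $u^j$ of conjugates of $m$, written in the generators introduced so far. The choices do not depend on $a$, the tuple contains $m$ and $m^*$, and $W_j(u^j)=x_j(a)$ in $\Gamma'$. For each entry $u$ of $u^j$ we add a new generator $o$ and the relation
\begin{equation}\label{blocks}
o=W_j(u^j)^{a_j}\,u\,W_j(u^j)^{-a_j}.
\end{equation}
This does not change the group. Let $o_j$ and $o_j^*$ be generators belonging to the entries $m$ and $m^*$, so that $o_j=\tau_j(a)m\tau_j(a)^{-1}$. For $j\leq k$ the element $\tau_j(a)$ is a power of $y_0$, and so it is represented by the word
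$$A_j=s\,o_j^*o_j^{-1}=[s,\tau_j(a)].$$

The choices are made as follows. The element $x_j(a)$ is a product of factors $y_0$, $y_1=(y_0y_1)y_0(y_0y_1)^{-1}$ and, if $j>k$, $A_i$. For $v=y_0$ or $v=A_i$ we have $v=[s,v]$, and hence
$$v=[s,[s,[s,[s,\ s\cdot vs^{-1}v^{-1}]]]].$$
Every conjugate of $s$ is a product of conjugates of $m$ and $m^{-1}$. Therefore $x_j(a)=B(h_1,\dots,h_r)$, where $B$ lies in $\gamma_5$ of a free group and the $h_i$ are conjugates of $m$. Add $m$ and $m^*$ to the list of the $h_i$. Let $W_j$ be the rigid word with this $B$, and give the letters $e,f_1,\dots,f_r$ the value $m$.

\textbf{Step 3.} If the test $w_i$ involves only $\tau_1,\dots,\tau_k$, let $\bar w_i$ be obtained by replacing each $\tau_j$ with $A_j$. Otherwise $w_i=\tau_\lambda(\tau_j\tau_\kappa)^{-1}$ with $j\leq k$, and we let $\bar w_i=o_\lambda A_jo_\kappa^{-1}A_j^{-1}$. In $\Gamma'$, the word $\bar w_i$ equals $w_i(a)$ in the first case, and is conjugate to $[w_i(a),m]$ in the second. The last relation is
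\begin{equation}\label{last}
m'=\Omega(\bar w_1,\dots,\bar w_t)\ m\ \Omega(\bar w_1,\dots,\bar w_t)^{-1}.
\end{equation}

Let $G(a)$ be the group given by (\ref{layers})--(\ref{last}). Each relation makes one generator conjugate to another, and these pairs are the edges of a tree. Take a trivial link of 2-spheres with the generators as meridians. For each relation, attach an orientation-compatible tube along an arc which represents the conjugating word. The result is a ribbon 2-knot $\Sigma(a)$ with group $G(a)$.

\begin{prop}\label{family}
If $\cS$ is solvable, then some $\Sigma(a)$ is smoothly unknotted. Otherwise every $G(a)$ has a non-abelian finite quotient.
\end{prop}

\begin{proof}
The result of attaching a tube to a surface depends only on the homotopy class of its core, whose ends may move along the surface \cite{Boy88}. So the following standard moves preserve the 2-knot.
\begin{enumerate}[(a)]
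\item Change a conjugating word using the other relations, or multiply it on the right by a power of the generator being conjugated.
\item Given relations $\alpha=vmv^{-1}$ and $\beta=vmv^{-1}$, replace the second by $\beta=\alpha$. This slides one tube along the other.
\item Use a relation $\beta=\alpha$ to eliminate the generator $\beta$.
\item Delete a generator which occurs only on the left of its own relation.
\end{enumerate}

Choose $a$ with all $w_i(a)=1$. By (a), we can replace (\ref{last}) with $m'=m$. By (d), we can then delete the generators of Step 2 in reverse order. Moves (a) and (c) identify $m'$, $\alpha_{01}$ and $\alpha_{02}$ with $m$, after which (a), (b) and (c) identify $\alpha_{03}$ with $\alpha_{04}$. The word $y_0$ is now trivial, so these generators are identified with $m$ as well. Once all $\alpha_{il}$ are identified with $m$, moves (b) and (c) identify the four generators $\alpha_{i+1,l}$ with each other. Then $y_{i+1}$ is trivial, and they too are identified with $m$. We end with one sphere and no tubes.

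Now suppose $\cS$ is not solvable, and fix $a$. Send $m$ to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $m'$ to $DmD^{-1}=D^2m$, where $D=S^{-1/4}$. Then $[m,m']=D^{-4}=S$. Choose $y_0,y_1$ as in Proposition \ref{machine} (ii). This determines the images of the $\bar w_i$. One of them is non-central, since $[T^b,m]$ has trace $2+b^2$. By Proposition \ref{machine} (ii) and (iii), the assignment extends to $\Gamma'$ with $\Omega(\bar w_1,\dots,\bar w_t)=D$. This is a non-abelian representation of $G(a)$. Finitely generated linear groups are residually finite by Malcev's theorem, so there is a non-abelian finite quotient.
\end{proof}

Next we give all the $\Sigma(a)$ a common cross-section. Rename the generators $m_0=m,m_1,\dots,m_c$. Divide $\{1,\dots,c\}$ into \textit{blocks}: one \textit{long block} for each stage $j\leq n$ of Step 2, and a singleton for each remaining generator. For a singleton $j$, let $W_j$ be the one-letter word and put $a_j=0$. All relations then read
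\begin{equation}\label{uniform}
m_i=W_j(u^j)^{a_j}\,u_i\,W_j(u^j)^{-a_j}\qquad(i\text{ in block }j),
\end{equation}
where $u_i$ is a conjugate of a generator, and a superscript $j$ denotes the tuple indexed by block $j$. Fix an index $i_0$ with $u_{i_0}=m_0$.

Let $U$ be the unlink with $2c$ components and standard meridians $p_i,q_i$, $1\leq i\leq c$. Define elements of $\Phi_U$ by
$$\mu_i=p_i^{-1}\,u_i(p_{i_0},q_1,\dots,q_c)\quad(i\neq i_0),\qquad\nu_j=W_j(q^j)^{-1}W_j(p^j).$$

We will use two elementary operations, here and in Section 3.

\textit{Puncturing.} Suppose we are given disjoint spheres in a 4-manifold, and a finite list of based meridians which includes one for every sphere. Push a finger of the relevant sphere along each basing path into a small ball around the base point, and remove the ball. This leaves a planar surface bounded by an unlink. The fundamental group of the complement is unchanged, and the standard meridians of the unlink map to the listed elements.

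\textit{Removing double points.} Suppose some curves in the boundary of a 4-manifold bound generically immersed disks or annuli. Each double point can be pushed off the boundary by a finger move along one sheet. So, after a homotopy of the curves in the boundary, they bound disjoint embedded disks or annuli.

\begin{lem}\label{halves}
The sphere $\Sigma(a)$ can be written as $X\cup_UY(a)$, where $X$ and $Y(a)$ lie in the two hemispheres. There are links $\mu,\nu\subset S^3-U$ representing the $\mu_i$ and the $\nu_j$, such that $\mu$ bounds disjoint disks in $D^4-X$ and $\nu$ bounds disjoint disks in $D^4-Y(a)$. None of $X$, $\mu$, $\nu$ depends on $a$.
\end{lem}

\begin{proof}
Obtain $X$ by puncturing the trivial link of 2-spheres, so that $q_i\mapsto m_i$ and $p_i\mapsto u_i$. The $\mu_i$ are null-homotopic in $D^4-X$, and removing double points gives $\mu$.

For block $j$, take a 3-ball $B^3$ containing an unlink $U_j$ with meridians $p^j$, and a proper arc $\beta\subset B^3-U_j$ representing $W_j(p^j)$. In $B^3\times I$, the annuli $U_j\times I$ join the circles $p_i$ at level $0$ to the circles $q_i$ at level $1$. They miss the disk $\beta\times I$, whose boundary represents $\nu_j$. Remove the exterior of $\beta$ in $B^3\times\{0\}$ from $\partial(B^3\times I)$. What remains is a solid torus $\Theta_j$ whose core represents $W_j(p^j)$, and whose interior contains $\nu_j$ and the circles $q_i$. Take the boundary sum over all blocks, away from the $\Theta_j$. This defines $Y(0)$ and $\nu$.

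Rotate $\Theta_j$ along its core $a_j$ times, damping the rotation near $\partial\Theta_j$. The resulting diffeomorphism of $S^3$ fixes $U\cup\nu$ pointwise. Extend it over $D^4$ by running the isotopy in a collar, and let $Y(a)$ be the image of $Y(0)$. Then $\nu$ still bounds disjoint disks in $D^4-Y(a)$. The surface $Y(a)$ consists of standard disks for $U$, with the disk of $q_i$ joined to that of $p_i$ by a thin tube running along $W_j(p^j)^{a_j}$. Comparing with (\ref{uniform}), we get $X\cup Y(a)=\Sigma(a)$.
\end{proof}

We now define $\eta$. For each pair $(i,j)$, take a $0$-framed parallel copy of $\mu_i$ and one of $\nu_j$. Push a finger of the first until it touches the second, and thicken the union to a punctured torus with $0$-framed bands. We can take these tori to be disjoint, and the boundary of the $(i,j)$-th torus to represent $[\mu_i,\nu_j]$. Compressing the tori along parallel copies of the disks in Lemma \ref{halves} shows that their boundaries bound disjoint disks both in $D^4-X$ and in $D^4-Y(a)$.

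Repeat the operation, pairing each of these boundary curves with its own small meridian $p_1$ of $U$. The new tori are bounded by a link $\eta$ whose components represent
\begin{equation}\label{eta}
\big[[\mu_i,\nu_j],p_1\big].
\end{equation}
Compressing along the disks just found gives disjoint disks for $\eta$ in $D^4-X$ and in $D^4-Y(a)$. If we forget $U$, we can instead compress along the small meridian disks, and we get disjoint disks for $\eta$ in $S^3$. On each torus the two compressing curves meet once, so the two resulting disks cobound a 3-ball, and these balls are disjoint. Hence $\eta$ is a trivial link which satisfies the hypothesis of Lemma \ref{satellite} for every $\Sigma(a)$. We define
$$L=U(\eta,J).$$

\begin{rmk}\label{effective}
All steps can be performed on triangulations, so a diagram of $L$ can be computed from $\cS$. In particular, the surfaces obtained by removing double points are known to exist, and so can be found by searching through subdivisions. Local flatness can be checked on vertex links, and the homotopy classes of the boundary curves can be checked in a free group. The number $2c$ of components does not depend on the constants $C$ in $\cS$.
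\end{rmk}

\subsection{Proof of Theorem \ref{thm ds}}
If $\cS$ is solvable, then $L$ is smoothly doubly slice by Proposition \ref{family} and Lemma \ref{satellite}.

Suppose $\cS$ is not solvable, and let $\Sigma'=X'\cup_LY'$ be any locally flat sphere with cross-section $L$. Both halves are planar. The Mayer-Vietoris sequence gives
\begin{equation}\label{MV}
0\to H_1(S^3-L)\to H_1(\Pi(X'))\oplus H_1(\Pi(Y'))\to\Z\to0.
\end{equation}
By Proposition \ref{signature}, the elements (\ref{eta}) die in $\Pi(X')$ and in $\Pi(Y')$. By Proposition \ref{free} (ii), a commutator which commutes with the meridian $p_1$ is trivial. So in both groups every $\mu_i$ commutes with every $\nu_j$.

\textbf{Step 1.} We show that one half kills all $\mu_i$ and the other kills all $\nu_j$. If some $\mu_i$ survives in a half, then the $\nu_j$ span a subgroup of rank at most $1$ in its first homology, by Proposition \ref{free} (ii). The $\nu_j$ of the singleton blocks are independent in $H_1(S^3-L)$, and there are more than two of them. By (\ref{MV}), all $\mu_i$ therefore die in one half, say in $\Pi(X')$.

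The $\mu_i$ are also independent in $H_1(S^3-L)$, so by (\ref{MV}) they are independent in $H_1(\Pi(Y'))$. There are at least two of them. Hence all $\nu_j$ die in $\Pi(Y')$, again by Proposition \ref{free} (ii).

\textbf{Step 2.} We recover a vector $a$. Let $\Phi_X$ be the free group on $m_0,\dots,m_c$. The $\mu_i$ normally generate the kernel of the epimorphism
$$\Phi_U\to\Phi_X,\qquad q_i\mapsto m_i,\quad p_i\mapsto u_i.$$
Thus $\Phi_U\to\Pi(X')$ factors through $\Phi_X$.

In a long block all the $u_i$ are conjugate to $m_0$. So the corresponding $p_i$ are equal in $H_1(\Pi(X'))$, and by (\ref{MV}) they are meridians of distinct components of $Y'$. Extend them to a basis of meridians. Since $W_j(q^j)=W_j(p^j)$ in $\Pi(Y')$, Proposition \ref{rigid} gives an integer $a_j$ with
\begin{equation}\label{recovered}
q_i=W_j(p^j)^{a_j}\,p_i\,W_j(p^j)^{-a_j}\qquad(i\text{ in block }j).
\end{equation}
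For a singleton, (\ref{recovered}) just says $\nu_j=1$. Thus $\Phi_U\to\Pi(Y')$ factors through the quotient $\Phi_Y$ of $\Phi_U$ by the relations (\ref{recovered}), which is free on $p_1,\dots,p_c$. By (\ref{uniform}), the pushout of $\Phi_X\leftarrow\Phi_U\to\Phi_Y$ is $G(a)$.

\textbf{Step 3.} The maps $\Phi_X\to\Pi(X')$ and $\Phi_Y\to\Pi(Y')$ hit a meridian of every component, so they are surjective on $H_1$. The ranks of the two free groups add up to $2c+1$, and by (\ref{MV}) so do the ranks of the two homology groups. Hence both maps are isomorphisms on $H_1$.

By Proposition \ref{family}, $G(a)$ has a non-abelian unitary representation. Restrict it to $\Phi_X$ and $\Phi_Y$, and extend these restrictions to $\Pi(X')$ and $\Pi(Y')$ by Theorem \ref{unitary}. The extensions agree on $\pi_1(S^3-L)$. By Van Kampen's theorem they define a non-abelian representation of $\pi_1(S^4-\Sigma')$.

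This proves (i) and (ii). The remaining assertions follow from the undecidability statement at the start of Subsection \ref{sub dioph} and from Remark \ref{effective}. \qed

\medskip
The proof does not apply to knots, since $\Pi(F)$ is cyclic when $F$ is connected. So it leaves Fox's original case unsettled.

\begin{que}
Is there an algorithm which decides whether a knot is doubly slice?
\end{que}

\section{Uncomputability of the slice Euler characteristic}
There is now only one hemisphere, and the representation we construct will be a representation of $\pi_1(D^4)$. Its generators cannot be loops in $S^3$. Instead, they will appear as elements which conjugate one meridian to another.

\subsection{A family of homology balls}
Regard $x_1,\dots,x_n$ as new letters. Let $\xi_1,\dots,\xi_b$ be the list $s,y_0,\dots,y_N,x_1,\dots,x_n$. To each $\xi_i$ we assign a relator $r_i$ in these letters and the $\tau_j$:
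\begin{itemize}
\item to $s$, the relation $s=\Omega(w_1,\dots,w_t)$;
\item to $y_i$, the relation of $\Gamma$ which has $y_i$ on the left;
\item to $x_j$, its defining equation from Subsection \ref{sub dioph}.
\end{itemize}
These relators are \textit{triangular}: after abelianization, $r_i$ is $\xi_i$ plus a combination of earlier generators and of those $\tau_j$ for which $x_j$ is earlier. Let $\mathcal P(a)$ be the balanced presentation obtained by substituting $\tau_j=x_j^{a_j}$. It presents a perfect group.

\begin{lem}\label{balanced}
If $\cS$ is solvable, then some $\mathcal P(a)$ is Andrews-Curtis trivial. Otherwise every $\mathcal P(a)$ presents a group with a non-trivial finite quotient.
\end{lem}

\begin{proof}
The relators $r_2,\dots,r_b$ present $\Gamma$. Andrews-Curtis moves allow us to multiply a relator by any consequence of the others. So if all $w_i(a)=1$, we can replace $r_1$ by $s$. Then $r_2,r_3,\dots$ reduce in turn to $\xi_2,\xi_3,\dots$.

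If $\cS$ is not solvable, Proposition \ref{machine} gives a representation of $\Gamma$ which sends both $s$ and $\Omega(w_1(a),\dots,w_t(a))$ to $S$. Now apply Malcev's theorem.
\end{proof}

Let $V_0$ be the connected sum of a copy of $S^1\times S^3$ for each of $s,y_0,\dots,y_N$ and a copy of $T^2\times D^2$ for each $j$. Its fundamental group is
$$\Lambda=\langle\xi_1,\dots,\xi_b,\tau_1,\dots,\tau_n\mid[x_j,\tau_j]=1\rangle.$$
Compose a linear automorphism of $T^2$ with the inclusion $S^1\times(S^1\times D^2)\subset S^1\times S^3$. In this way we obtain, for every $a$, an embedding of $V_0$ in $\#_b\,S^1\times S^3$ which sends $\tau_j$ to $x_j^{a_j}$.

Let $V_1$ be the result of surgery on $V_0$ along loops representing $r_1,\dots,r_b$. Then $V_1$ embeds in the boundary $Z(a)$ of an orientable 5-dimensional 2-handlebody with presentation $\mathcal P(a)$. Each $Z(a)$ is a smooth homology sphere. If $\mathcal P(a)$ is Andrews-Curtis trivial, then the handlebody is a 5-ball and $Z(a)$ is diffeomorphic to $S^4$ \cite{AC65}.

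\subsection{Proof of Theorem \ref{thm chi}}
We need one more algebraic fact, which is proved in Appendix A.

\begin{prop}\label{conjugacy}
Let $F$ satisfy (\ref{standing}), and let $u,v$ be distinct elements of a basis of $\Pi(F)$. Suppose $(gug^{-1})(hvh^{-1})$ is conjugate to $uv$. Then $g$ and $h$ have the same image under every homomorphism from $\Pi(F)$ to a residually nilpotent group which kills $u$ and $v$.
\end{prop}

\textbf{Step 1: the link.} Consider the $b$ belt spheres of the surgeries in $V_1$, whose meridians are the $r_i$. Add two small unknotted spheres with meridians $e$ and $f$. The complement of all these spheres has fundamental group $\Lambda*\langle e,f\rangle$.

Let $\mathcal W\subset\Lambda$ be the finite set consisting of $1$, the generators and their inverses, the elements $x_j\tau_j$, and all initial subwords of the $r_i$, including the $r_i$ themselves. Puncture the spheres to obtain a manifold $V$, which is $V_1$ minus a ball, and a planar surface in $V$ bounded by an unlink $U\subset S^3$ with meridians
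$$\rho_i\mapsto r_i\quad(1\leq i\leq b),\qquad e_g\mapsto geg^{-1},\quad f_g\mapsto gfg^{-1}\quad(g\in\mathcal W).$$
The following pairs of loops are freely homotopic in the complement of this surface:
\begin{equation}\label{annuli}
e_gf_{gh}\sim e_1f_h\quad(g,h,gh\in\mathcal W),\qquad e_1f_{r_i}\sim e_1\cdot\rho_if_1\rho_i^{-1}\quad(1\leq i\leq b).
\end{equation}
By removing double points, we realize these homotopies by disjoint embedded annuli in that complement. Adding the annuli gives a planar surface $F_0\subset V$. Let $L_0\subset S^3$ be its boundary. Say $F_0$ has $c$ components and $L_0$ has $\ell$ components, and put $\chi_0=\chi(F_0)=2c-\ell$.

Choose one boundary circle on each component of $F_0$, and join it to the other boundary circles of that component by disjoint arcs. Call all these arcs $\beta_1,\beta_2,\dots$. Choose an integer $C$ larger than $3\ell+|\sigma(L')|$ for every sublink $L'$ of $L_0$. Let $J_i$ be the connected sum of $2^iC$ right-handed trefoils. A neighborhood of $\beta_i$ in $(V,F_0)$ has the form $(B^3,\text{unknotted arc})\times I$, and we replace the unknotted arc by one knotted as $J_i$. This ties local knots $J_i$ and $-J_i$ into the circles at the ends of $\beta_i$. Let $L$ be the resulting link. It is computable from $\cS$, as in Remark \ref{effective}.

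By construction, $L$ bounds a smooth surface of Euler characteristic $\chi_0$ in $V$, and hence in the punctured $Z(a)$ for every $a$. If $\cS$ is solvable, then one of these is $D^4$ by Lemma \ref{balanced}. This proves (i).

\textbf{Step 2: the components.} Suppose $L$ bounds a locally flat surface $F\subset D^4$ with $\chi(F)\geq\chi_0$. If $F$ has $c'$ components and total genus $g'$, this means $g'\leq c'-c$. In particular, $b_1(F)\leq3\ell$.

A component $F'$ of $F$ satisfies the Murasugi inequality $|\sigma(\partial F')|\leq b_1(F')$, which holds for locally flat surfaces \cite{KT76, Pow17}. On the other hand,
$$\sigma(\partial F')=\sigma(L')+\sum_i\epsilon_i\,\sigma(J_i),$$
where $L'$ is a sublink of $L_0$. Here $\epsilon_i=\pm1$ if exactly one end of $\beta_i$ lies on $L'$, and $\epsilon_i=0$ otherwise. If some $\epsilon_i\neq0$, the sum is a non-zero multiple of $C$, which is impossible.

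So circles on the same component of $F_0$ lie on the same component of $F$. Hence $c'\leq c$, which forces $c'=c$ and $g'=0$. Thus $F$ is planar, and it groups the boundary circles exactly as $F_0$ does.

\textbf{Step 3: the representation.} Let $F_1\subset F$ be the part bounded by the circles coming from $U$, and let $F_2\subset F_1$ consist of the $b$ disks with meridians $\rho_i$. Their boundaries are split unions of knots, so both satisfy (\ref{standing}). The remaining components of $F$ are annuli, so the conjugacies (\ref{annuli}) hold in $\Pi(F_1)$.

In $\Pi(F_1)$, each $e_g$ is conjugate to $e_1$ and each $f_g$ is conjugate to $f_1$. Choose conjugating elements, trivial for $g=1$, and let $\theta'(g)$ and $\theta(g)$ be their respective images in $\Pi(F_2)$. The map $\Pi(F_1)\to\Pi(F_2)$ kills all $e_g$ and $f_g$. Apply Proposition \ref{conjugacy} to (\ref{annuli}), with $u=e_1$ and with $v=f_h$ or $v=\rho_if_1\rho_i^{-1}$. We obtain
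$$\theta'(g)=\theta(gh)\theta(h)^{-1},\qquad\theta(r_i)=\rho_i.$$
Taking $h=1$ gives $\theta'=\theta$. So $\theta(gh)=\theta(g)\theta(h)$ whenever $g,h,gh\in\mathcal W$. By the choice of $\mathcal W$, the values of $\theta$ on the generators define a homomorphism $\theta\colon\Lambda\to\Pi(F_2)$ with $\theta(r_i)=\rho_i$.

Let $C_i\subset H_1(\Pi(F_2))\cong\Z^b$ be generated by $\theta(\xi_i)$, together with $\theta(\tau_j)$ if $\xi_i=x_j$. Each $C_i$ is cyclic by Proposition \ref{free} (ii). Their sum contains the basis $(\rho_i)$, so $\Z^b=\bigoplus C_i$. By triangularity, the determinant of $(\rho_i)$ in this decomposition is, up to sign, the product of the multiplicities of the $\theta(\xi_i)$ in $C_i$. Hence $\theta(\xi_i)$ generates $C_i$, and the $\theta(\xi_i)$ form a basis of $\Pi(F_2)$. Proposition \ref{free} (ii) now gives integers $a_j$ with $\theta(\tau_j)=\theta(x_j)^{a_j}$.

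Thus the free group on the $\xi_i$ maps to $\Pi(F_2)$, and the relators of $\mathcal P(a)$ map to the meridians $\rho_i$. By Theorem \ref{unitary}, any unitary representation of the group presented by $\mathcal P(a)$ extends to a representation of $\Pi(F_2)$ which kills the meridians. That is a representation of $\pi_1(D^4)$, so it is trivial. By Lemma \ref{balanced}, $\cS$ is solvable. This proves (ii). \qed

\begin{proof}[Proof of Corollary \ref{cor ball}]
Take a polynomial with no integer zero. The link $L$ bounds a smooth surface of Euler characteristic $\chi_0$ in the punctured homology sphere $Z(0)$, while $\chi_4^{top}(L)<\chi_0$.
\end{proof}

\appendix
\section{}
Here we prove Propositions \ref{rigid} and \ref{conjugacy}. Both rest on the following lemma.

\begin{lem}\label{prefix}
Let $\mathcal Y$ be a finite set of free generators of a free associative algebra. If $\sum_{y\in\mathcal Y}[y,u_y]=0$, then every $u_y$ lies in the subalgebra generated by $\mathcal Y$.
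\end{lem}

\begin{proof}
Discard from the $u_y$ all monomials in $\mathcal Y$. The equation still holds, and every remaining monomial contains a letter outside $\mathcal Y$. If any remain, choose one whose initial string of letters from $\mathcal Y$ is longest, say the monomial $M$ of $u_y$. Then $yM$ occurs in $yu_y$. It does not occur in $y'u_{y'}$ for $y'\neq y$, nor in any $u_{y'}y'$. So it cannot cancel, a contradiction.
\end{proof}

Write $\Pi=\Pi(F)$, and let $\mathcal L$ be its graded Lie ring, which is free by Proposition \ref{free}. We use the same letter for a basis element and for its class in $\mathcal L$.

\begin{proof}[Proof of Proposition \ref{conjugacy}]
After multiplying $g$ and $h$ on the left by the same element, we may assume $(gug^{-1})(hvh^{-1})=uv$. We work in $\varprojlim\Pi/\gamma_k\Pi$. Let $r$ be the retraction which fixes $u,v$ and kills the rest of the basis. It suffices to show that $g=r(g)$ and $h=r(h)$.

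Write $g=g_1r(g)$ and $h=h_1r(h)$, and put $u'=r(g)ur(g)^{-1}$ and $v'=r(h)vr(h)^{-1}$. Applying $r$ to the equation gives $u'v'=uv$. Hence
$$(g_1u'g_1^{-1})(h_1v'h_1^{-1})=u'v'.$$
Suppose $g_1,h_1$ are not both trivial. Let $G,H\in\mathcal L$ be their classes in the lowest degree in which one of them is non-zero. Then $[G,u]+[H,v]=0$. By Lemma \ref{prefix}, $G$ and $H$ involve only $u$ and $v$, so they are fixed by $r$. They are also killed by $r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Write $p=(e,f_1,\dots,f_r,h_1,\dots,h_r)$, and let $\partial=[e,\cdot\,]$ act on $\mathcal L$. The leading term of $W(p)$ is
$$R=\sum_{i=1}^r i\,[\partial f_i,\partial h_i].$$
The classes of the $q_i$ in degree $1$ are basis elements, and substituting them into $R$ gives $R$ again. Since $R$ involves all $2r+1$ letters, they are a permutation of the $p_i$. The permutation fixes $e$, which is the only letter occurring twice in a monomial. It also preserves the form $\sum i\,f_i\wedge h_i$. So it is the identity, and $q_i$ is conjugate to $p_i$ for each $i$.

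Suppose $q\neq p$. Let $d\geq1$ be maximal such that all $q_ip_i^{-1}$ lie in $\gamma_{d+1}\Pi$. Their classes in degree $d+1$ define a non-zero derivation $D$ of degree $d$, from the Lie subring generated by $p$ to $\mathcal L$. The class of $W(q)W(p)^{-1}$ in degree $d+4$ is $D(R)$, so $D(R)=0$.

Write the first entry of $q$ as $\tilde g^{-1}e\tilde g$, where the class of $\tilde g$ in $H_1$ has no $e$-component. If $\tilde g\neq1$, its leading term does not commute with $e$. Hence $\tilde g\in\gamma_d\Pi$ and $D(e)=[e,g]$, where $g$ is the class of $\tilde g$ in degree $d$. For $v\in\{f_i,h_i\}$ write $D(v)=[v,g]+k_v$. Then
\begin{equation}\label{Dv}
D(\partial v)=\partial k_v+[\partial v,g].
\end{equation}
We claim that all $k_v$ vanish.

Let $\mathcal V$ be the rational span of the basis elements other than $e$. By Lazard elimination \cite{Reu93}, the ideal of $\mathcal L\otimes\Q$ generated by $\mathcal V$ is a free Lie algebra on the elements $\partial^jv$, where $j\geq0$ and $v\neq e$ is a basis element. This ideal contains $g$ and the $k_v$. Its enveloping algebra $\mathcal T$ is the free associative algebra on the same elements. Let $\mathcal B\subset\mathcal T$ be the subalgebra generated by the $\partial v$. Applying Lemma \ref{prefix} in $\mathcal T$ to the equation $D(R)=0$, we find that $D(\partial v)\in\mathcal B$ for $v\in\{f_i,h_i\}$.

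Identify the span of the words of length $n$ in $\mathcal T$ with the polynomials in $t_1,\dots,t_n$ taking values in $\mathcal V^{\otimes n}$, by
$$\partial^{j_1}v_1\cdots\partial^{j_n}v_n\ \longleftrightarrow\ t_1^{j_1}\cdots t_n^{j_n}\ v_1\otimes\dots\otimes v_n.$$
Then $\partial$ is multiplication by $t_1+\dots+t_n$, and $\mathcal B$ corresponds to the products of $t_1\cdots t_n$ with constant tensors.

Let $G$ be the length $n$ part of $g$ divided by $t_1\cdots t_n$, where $n\geq1$. Take the length $n+1$ part of (\ref{Dv}), divide by $t_0\cdots t_n$, and restrict to the hyperplane $t_0+\dots+t_n=0$. We find that
$$v\otimes G(t_1,\dots,t_n)-G(t_0,\dots,t_{n-1})\otimes v$$
is constant there, wherever it is defined. Subtracting its values at two points gives $v\otimes H=H'\otimes v$, where $H$ and $H'$ are the corresponding differences of values of $G$. So $H'\in v\otimes\mathcal V^{\otimes(n-1)}$. This holds for both $v=f_1$ and $v=h_1$, and hence $H'=0$. Since $t_0,\dots,t_{n-1}$ are coordinates on the hyperplane, $G$ is constant. Thus $g\in\mathcal B$.

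Now (\ref{Dv}) gives $\partial k_v\in\mathcal B$. But $t_1+\dots+t_n$ divides $t_1\cdots t_n$ only when $n=1$, so $k_v\in\mathcal V$. As $k_v$ has degree $d+1\geq2$, it is zero, as claimed.

Therefore $D=[\,\cdot\,,g]$, and $[R,g]=0$. So $g$ is a non-zero multiple of $R$, and in particular $d=4$. The multiple is an integer, since the monomial $ef_1eh_1$ has coefficient $1$ in $R$. Write $g=-aR$, and replace each $q_i$ by $W(p)^{-a}q_iW(p)^a$. The new tuple satisfies the same hypotheses, and it agrees with $p$ modulo $\gamma_6\Pi$. If it differed from $p$, the argument above would give $d=4$ for it, which is false. Hence it equals $p$.
\end{proof}

\end{document}
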